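\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{\bf Breathers in non-integrable generalized Korteweg -- de Vries and Klein -- Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that exact breathers do not require integrability. Take a generalized Korteweg -- de Vries equation whose nonlinearity is smooth and starts with a focusing odd power. After an arbitrarily small smooth change of the nonlinearity, which keeps its Taylor series at the origin, the equation has infinitely many exponentially localized breathers. The same holds for the nonlinear Klein -- Gordon equation on the line. In particular, the existence of breathers does not characterize the sine-Gordon equation among wave equations with smooth nonlinearity.
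\end{abstract}

\section{Introduction and main results}

Let $f\in C^\infty(\R)$ be real, with $f(0)=f'(0)=0$. The generalized Korteweg -- de Vries equation
\begin{equation}\label{gkdv}
\p_tu+\p_x\big(\p_x^2u+f(u)\big)=0,\qquad x\in\R,
\end{equation}
conserves the momentum $\mathscr N(u)=\frac12\int u^2dx$ and the energy $E(u)=\int(\frac12u_x^2-\int_0^uf)\,dx$. The dynamics near its solitary waves $\phi_c(x-ct)$ is well studied. Write $\mathscr N_c=\mathscr N(\phi_c)$. Bona, Souganidis, and Strauss \cite{BSS} proved orbital stability for $\mathscr N_c'>0$ and instability for $\mathscr N_c'<0$. Comech, Cuccagna, and Pelinovsky \cite{CCP} proved instability in the critical case $\mathscr N_c'=0$, under spectral and non-degeneracy hypotheses. Asymptotic stability is due to Pego and Weinstein \cite{PW} and to Martel and Merle \cite{MM}.

The last three works rely on one mechanism: whatever is not a solitary wave is radiated away. One would like to know whether this remains true away from the solitary waves, so that every bounded solution resolves into solitary waves and decaying radiation. The simplest obstruction is a breather.

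\begin{definition}
A smooth solution $u$ is a breather if, for some $c\in\R$, the function $u(x+ct,t)$ is periodic and non-constant in $t$ and decays exponentially as $|x|\to\infty$, uniformly in $t$.
\end{definition}

Breathers are known for the modified KdV equation, $f=u^3$, and for the Gardner equation, $f=\alpha u^2+u^3$; see \cite{Wad,PG,AM}. Both equations are completely integrable. Nonexistence results for other $f$ are given in \cite{MP}. To our knowledge, no breather has been found for a smooth $f$ that is not integrable on the range of the solution.

The question is older for the Klein -- Gordon equation
\begin{equation}\label{kg}
\p_t^2u-\p_x^2u+u=f(u),\qquad x\in\R;
\end{equation}
see \cite{Bre,Wei}. The only known smooth example is, up to scaling, the sine-Gordon equation, $f=u-\sin u$, and it has long been expected that there are no others. The evidence concerns analytic $f$. Segur and Kruskal \cite{SK} argued that small breathers of the $\phi^4$ model exist to all orders of perturbation theory but are destroyed by exponentially small radiation. Gomide, Guardia, Seara, and Zeng \cite{GGSZ} proved such a breakdown for generic odd analytic $f$. The rigidity of the sine-Gordon family was established by Kichenassamy \cite{Kic}, by Birnir, McKean, and Weinstein \cite{BMW}, and by Denzler \cite{Den93,Den95}. The existence results allow small non-decaying tails \cite{GS,Lu}, coefficients that depend on $x$ \cite{BCLS}, or a singular nonlinearity \cite{AKT}.

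We show that for smooth $f$ the expectation is false, for both equations and far from the integrable cases.

\begin{assumption}\label{ass}
$f_0\in C^\infty(\R)$ is real, and $f_0(u)=au^p+O(u^{p+1})$ as $u\to0$, where $a>0$ and $p\ge3$ is odd.
\end{assumption}

Let $A$ be the positive even decaying solution of
\begin{equation}\label{envelope}
-A''+A=\kappa A^p,\qquad \kappa=\frac1\pi\int_0^{2\pi}\cos^{p+1}\theta\,d\theta,
\end{equation}
and put $U_0(\theta,y)=A(y)\cos\theta$. For small $\e>0$ we look for breathers of (\ref{gkdv}) of the form
\begin{equation}\label{form-kdv}
\begin{gathered}
u=\eta\,U\big(x-c_\e t-\omega t,\ \e(x-c_\e t)\big),\\
c_\e=\e^2-3,\qquad\omega=2+2\e^2,\qquad a\eta^{p-1}=3\e^2,
\end{gathered}
\end{equation}
where $\eta>0$ and $U(\theta,y)$ is $2\pi$-periodic in $\theta$.

\begin{theorem}[Main Theorem]\label{main}
Let $f_0$ satisfy Assumption~\ref{ass}.
\begin{enumerate}
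\item For every sufficiently small $\e>0$ there is $g_\e\in C_c^\infty((0,\eta A(0)))$ such that (\ref{gkdv}) with $f=f_0+g_\e$ has a breather of the form (\ref{form-kdv}). As $\e\to0$, the profile $U$ tends to $U_0$, and
\[
\norm{g_\e}_{C^k}=O(\e^n)\qquad\text{for all }k,n.
\]
\item For any $k$ and any $\delta>0$ there is $f\in C^\infty(\R)$ with
\[
\operatorname{supp}(f-f_0)\subset[0,\delta],\qquad\norm{f-f_0}_{C^k}<\delta,
\]
such that (\ref{gkdv}) has infinitely many breathers $B_j$. They have the form (\ref{form-kdv}) with $\e=\e_j\to0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{main-kg}
Both statements of Theorem~\ref{main} hold for equation (\ref{kg}), with breathers of the form
\begin{equation}\label{form-kg}
u=\eta\,U(\omega t,\e x),\qquad\omega=\sqrt{1-\e^2},\qquad a\eta^{p-1}=\e^2.
\end{equation}
\end{theorem}

\begin{remark}
The function $f$ has the Taylor series of $f_0$ at the origin. It equals $f_0$ for $u\le0$, and the breathers take both signs. So for $f_0=u^3+u^4$, $u^5$, or $u^7$, neither equation coincides with an integrable one on the range of any of these breathers. For $f_0=u^3+u^4$, equation (\ref{gkdv}) also has inelastic soliton collisions \cite{Mun}.
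\end{remark}

For $p=3$ one has $\norm{B_j(t)}_{H^1}=O(\e_j^{1/2})$. Hence there are arbitrarily small solutions in the energy space that do not disperse. The same happens near each stable solitary wave.

\begin{theorem}\label{soliton}
Let $p=3$, and let $f$ and $B_j$ be those constructed in Theorem~\ref{main}~(ii). Let $\phi_c$, $c>0$, be a solitary wave with $\mathscr N_c'>0$. For every large $j$, equation (\ref{gkdv}) has a distributional solution $u\in L^\infty([T,\infty),H^1(\R))$, for some $T$, such that
\[
\lim_{t\to+\infty}\norm{u(t)-\phi_c(\cdot-ct)-B_j(t)}_{H^1}=0.
\]
\end{theorem}

Thus the resolution into solitary waves and decaying radiation fails in every $H^1$-neighborhood of $\phi_c$. This is consistent with \cite{PW,MM}, where convergence holds with a weight or on a right half-line, because the $B_j$ move to the left. It shows that this convergence cannot be made uniform on $\R$ merely by excluding the integrable equations.

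\begin{remark}
The nonlinearities that we construct are not claimed to be analytic, and we prove nothing about the equation with $f_0$ itself. The analytic case stays open. Nonlinearities with a quadratic term, such as that of the $\phi^4$ model, are not treated.
\end{remark}

\noindent{\it Strategy of the proof and the structure of the paper.}\quad
Each time harmonic of a wave packet resonates with a linear wave, so a breather must satisfy infinitely many conditions. Conditions of this kind drive the rigidity results \cite{BMW,Den93}. We solve them instead, with the nonlinearity as the unknown. If $\gamma$ oscillates at a suitable rate, then $\gamma(U)$ resonates with the $m$-th linear wave along the curve where the fronts of that wave touch the level curves of $U$, and it hardly affects the other waves. In this way one function of one variable controls all the harmonics.

Section~\ref{s-red} puts both equations into a common form. Section~\ref{s-lin} studies the linearization at a wave packet. The main step, the control of the radiation, is in Section~\ref{s-rad}. It loses derivatives, and Section~\ref{s-nl} overcomes the loss by the method of Nash and Moser \cite{Mos}. Theorems~\ref{main} and~\ref{main-kg} are proved in Section~\ref{s-choice}, and Theorem~\ref{soliton} in Section~\ref{s-sol}. Appendix~\ref{s-app} contains the classical formal expansion from which the iteration starts.

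\section{Reduction to an equation on the cylinder}\label{s-red}

We work with functions $F(\theta,y)=\sum_nF_n(y)e^{in\theta}$ on $(\R/2\pi\mathbb Z)\times\R$ and with the pairing $\br{F,\tilde F}=\iint F\tilde F\,d\theta\,dy$. For integers $s\ge0$, let $X^s$ be the space with the norm
\[
\norm F_s=\norm{\cosh(y/2)F}_{H^s},
\]
and let $X^\infty=\bigcap_sX^s$. For a function of one variable, $\norm\cdot_s$ is the norm of $H^s(\R)$. We write $\br n=1+|n|$, and $\Pi$ is the projection onto the harmonics $n=\pm1$.

A function is \emph{symmetric} if it is real and $F(-\theta,-y)=F(\theta,y)$. It is \emph{admissible} if it is symmetric and, in the case of equation (\ref{kg}), also even in $y$.

Put $N(z)=f(\eta z)/(a\eta^p)$. In both cases it suffices to solve
\begin{equation}\label{eq}
\cP V=N(\cQ V)
\end{equation}
and to set $U=\cQ V$. Here $\cP$ and $\cQ$ act on the $n$-th harmonic by the following polynomials in $\p_y$. For (\ref{kg}),
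\[
\cP_n=\e^{-2}(1-n^2\omega^2)-\p_y^2,\qquad\cQ_n=1.
\]
For (\ref{gkdv}), let $D=in+\e\p_y$ and $P_n(\zeta)=\zeta^3-c_\e\zeta-in\omega$. The $n$-th harmonic of the equation reads $P_n(D)U_n+3\e^2D\,N(U)_n=0$, and we take
\[
\cP_n=-\frac{P_n(D)}{3in\e^2},\quad\cQ_n=\frac D{in}\quad(n\ne0);\qquad
\cP_0=\frac{c_\e-\e^2\p_y^2}{3\e^2},\quad\cQ_0=1.
\]
In this case $\cP_{\pm1}=(1\mp\frac{i\e}3\p_y)(1-\p_y^2)$. For both equations, $\cP$ and $\cQ$ preserve admissibility, and
\begin{equation}\label{PQ}
\norm{\cP V}_s\le C_s\e^{-2}\norm V_{s+3},\qquad\norm{\cQ V-V}_s\le C_s\e\norm V_{s+1}.
\end{equation}

The resonant linear waves are $\cos\varphi_m$, $m\in\mathcal M$, where $\varphi_m=\ell_my-m\theta$. For (\ref{kg}),
\[
\mathcal M=\{2,3,\dots\},\qquad\e\ell_m=\sqrt{m^2\omega^2-1}.
\]
For (\ref{gkdv}),
\[
\mathcal M=\{0,1,2,\dots\},\qquad\e\ell_m=m+\xi_m,
\]
where $\xi_m$ is the positive root of $\xi^3+c_\e\xi=m\omega$. This root increases with $m$. Hence, in both cases,
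\begin{equation}\label{ell}
C^{-1}\br m\le\e\ell_m\le C\br m,\qquad\e|\ell_m-\ell_n|\ge\tfrac12|m-n|.
\end{equation}
We set $R_mF=\br{F,\cos\varphi_m}$. Integration by parts in $y$ gives
\begin{equation}\label{R}
|R_mF|\le C_s\ell_m^{-s}\norm F_s.
\end{equation}

\begin{lemma}\label{l-K}
For small $\e>0$ there is an operator $K=K^0+K^1$,
\begin{equation}\label{K}
K^0=(1-\p_y^2)^{-1}\Pi,\qquad(K^1F)_n=k_n*F_n,\qquad\norm{k_n}_{L^\infty}\le C\e\br n^{-1/3},
\end{equation}
with the following properties.
\begin{enumerate}
\item $K$ is the convolution with a real even distribution on the cylinder, and it preserves admissibility.
\item If $F\in X^\infty$ is admissible and $R_mF=0$ for all $m\in\mathcal M$, then there is an admissible $V\in X^\infty$ with
\[
\cP V=F,\qquad\cQ V=KF,\qquad\norm V_s\le C_s\norm F_{s+1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E_\mu$ be the decaying fundamental solution of $\p_y-\mu$ if $\Re\mu\ne0$, and let $E_\mu=\frac12\operatorname{sgn}(y)e^{\mu y}$ if $\Re\mu=0$. Then $|E_\mu|\le1$. The roots $\mu$ of $\cP_n$ are listed below and are simple. Put
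\begin{equation}\label{partial}
V_n=\sum_\mu\frac{E_\mu*F_n}{\cP_n'(\mu)},\qquad
(KF)_n=\sum_\mu\frac{\cQ_n(\mu)}{\cP_n'(\mu)}\,E_\mu*F_n.
\end{equation}
By partial fractions, $\cP V=F$ and $\cQ V=KF$. Statement (i) follows from the identities $\overline{\cP_n(\mu)}=\cP_n(-\bar\mu)=\cP_{-n}(\bar\mu)$, the same identities for $\cQ_n$, and the evenness of $\cP_n$ in the case of (\ref{kg}).

For (\ref{kg}), the roots are $\pm1/\e$ if $n=0$, $\pm1$ if $|n|=1$, and $\pm i\ell_{|n|}$ otherwise. This gives (\ref{K}).

For (\ref{gkdv}), the roots of $\cP_0$ are $\pm i\ell_0$, with coefficients $O(\e)$ in (\ref{partial}). For $n\ge1$ the roots are $\mu=(\zeta-in)/\e$, where
\[
\zeta=-i\xi_n\quad\text{or}\quad\zeta=\tfrac i2\xi_n\pm\big(\tfrac34\xi_n^2+c_\e\big)^{1/2},
\qquad\text{and}\qquad
\frac{\cQ_n(\mu)}{\cP_n'(\mu)}=-\frac{3\e\zeta}{P_n'(\zeta)}.
\]
The first of them is $\mu=-i\ell_n$. Since $\xi_1=2$, the other two roots for $n=1$ are $\mu=\pm1$. Their coefficients are $\mp\frac12+O(\e)$, so they produce the kernel $\frac12e^{-|y|}+O(\e)$. For all the remaining roots, $|\zeta|\le Cn^{1/3}$ and $|P_n'(\zeta)|\ge C^{-1}n^{2/3}$. This proves (\ref{K}).

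In both cases $|\cP_n'(\mu)|^{-1}\le C\br n$, and each root is imaginary or has $|\Re\mu|\ge1$. In the second case, convolution with $E_\mu$ is uniformly bounded in $L^2(e^{|y|}dy)$. If $\mu$ is imaginary, then admissibility and $R_{|n|}F=0$ give $\int e^{-\mu y}F_n\,dy=0$. Hence
\[
E_\mu*F_n(y)=\int_{-\infty}^ye^{\mu(y-y')}F_n(y')\,dy'=-\int_y^\infty e^{\mu(y-y')}F_n(y')\,dy'.
\]
The first formula for $y<0$ and the second for $y>0$ give the same weighted bound. The derivatives of $F$ obey the same vanishing conditions, and (ii) follows.
\end{proof}

From here until Section~\ref{s-sol} we treat the two equations together.

\section{Linearization at a wave packet}\label{s-lin}

Let $q_0=pU_0^{p-1}$. We will fix a large integer $M$, and then small numbers $\delta_0,\e_0>0$ that depend only on $p$ and $M$. We always assume $0<\e\le\e_0$.

\begin{definition}
A background is a pair of admissible functions $U,q\in X^\infty$ such that
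\begin{equation}\label{close}
\norm{U-U_0}_M+\norm{q-q_0}_M\le\delta_0.
\end{equation}
Given constants $(\Gamma_s)_{s\ge0}$, the background has frequency $\lambda\ge1$ if
\begin{equation}\label{freq}
\norm U_s+\norm q_s\le\Gamma_s\lambda^{(s-M)_+}\qquad\text{for all }s.
\end{equation}
\end{definition}

In this section and the next, the constants $C$ are the same for all backgrounds. The constants $C_s$ may also depend on $s$ and on the sequence $(\Gamma_j)$. None of them depends on $\e$, $\lambda$, $m$, or $n$.

\begin{lemma}\label{l-G}
The operator $1-qK$ is invertible on the symmetric functions in $X^0$. Its inverse $G$ preserves admissibility and has the following properties.
\begin{enumerate}
\item $\norm{Gh}_s\le C\norm h_s$ for $s<M$.
\item If the background has frequency $\lambda$, if $\lambda'\ge\lambda$, and if $\norm h_j\le(\lambda')^j$ for $j\le s$, then $\norm{Gh}_s\le C_s(\lambda')^s$.
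\end{enumerate}
The same holds for $1-q_0K^0$.
\end{lemma}

\begin{proof}
The operator $q_0K^0$ is compact on $X^0$. Let $F=q_0K^0F$ be symmetric. Then $K^0F=v_+\cos\theta+v_-\sin\theta$, with $v_+$ even and $v_-$ odd, and
\[
(1-\p_y^2-p\kappa A^{p-1})v_+=0,\qquad(1-\p_y^2-\kappa A^{p-1})v_-=0.
\]
The decaying solutions of these equations are the multiples of $A'$ and of $A$, respectively. They have the wrong parities, so $F=0$. Thus $1-q_0K^0$ is invertible.

By (\ref{K}), $K^0$ and $\e^{-1}K^1$ are bounded from $X^0\subset L^1_yL^2_\theta$ to $L^\infty_yL^2_\theta$. Also $\norm{qW}_0\le C\norm q_1\norm W_{L^\infty_yL^2_\theta}$. Therefore $qK-q_0K^0$ has norm $O(\delta_0+\e)$ on $X^0$, and $G$ exists and is uniformly bounded.

Apply $s$ derivatives to $F=qKF+h$; difference quotients justify this. They commute with $K$. Consider the terms in which all the derivatives fall on $F$. The one with $K^1$ is absorbed, since $qK^1$ has norm at most $\frac12$ on $X^0$. The one with $K^0$ is bounded by $\norm F_{s-1}$, up to a constant. Hence, with a constant $c_s$ that is the same for all backgrounds,
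\[
\norm F_s\le c_s\Big(\norm h_s+\sum_{j<s}\norm q_{s+1-j}\norm F_j\Big).
\]
Both estimates follow by induction on $s$.
\end{proof}

The next lemma says that the background hardly distorts the resonant waves.

\begin{lemma}\label{l-Psi}
Let $M\ge7k+6$. For every symmetric $F\in X^0$,
\[
R_mGF=\br{F,\Psi_m},\qquad\Psi_m=\Re(e^{i\varphi_m}\sigma_m),\qquad\norm{\sigma_m-1}_{C^k}\le C\ell_m^{-1/3}.
\]
\end{lemma}

\begin{proof}
On bounded symmetric functions, $1+KGq$ is the inverse of $1-Kq$. Put $\Psi_m=(1+KGq)\cos\varphi_m$. By Lemma~\ref{l-K}~(i),
\[
R_mGF=\br{GF,(1-Kq)\Psi_m}=\br{(1-qK)GF,\Psi_m}=\br{F,\Psi_m}.
\]

Define $L\sigma=e^{-i\varphi_m}K(qe^{i\varphi_m}\sigma)$. The contribution of $K^1$ to the $l$-th harmonic of $L\sigma$ is $(k_{l-m}e^{-i\ell_my})*(q\sigma)_l$. Its kernel is bounded by
\[
C\e\br{l-m}^{-1/3}\le C\ell_m^{-1/3}\br l^{1/3}.
\]
The operator $K^0$ contributes to two harmonics, with the kernel $\frac12e^{-|y|-i\ell_my}$. This kernel has a primitive of size $O(\ell_m^{-1})$. We let all derivatives fall on $q\sigma$ and sum over $l$ by the Cauchy -- Schwarz inequality. This gives
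\[
\norm{L\sigma}_{C^j}\le C\ell_m^{-1/3}\norm{q\sigma}_{j+1}\le C\ell_m^{-1/3}\norm\sigma_{C^{j+1}},\qquad j<M.
\]
With $J=6k+4$, write
\[
\Psi_m=\Re\Big(e^{i\varphi_m}\sum_{j<J}L^j1\Big)+\tilde\Psi_m,\qquad
\tilde\Psi_m=(1+KGq)\Re(e^{i\varphi_m}L^J1).
\]
By Lemma~\ref{l-G}~(i), the operator $1+KGq$ is bounded from $C^{k+1}$ to $C^k$. Hence
\[
\norm{e^{-i\varphi_m}\tilde\Psi_m}_{C^k}\le C\ell_m^{2k+1-J/3}=C\ell_m^{-1/3}.
\]
We take $\sigma_m=\sum_{j<J}L^j1+e^{-i\varphi_m}\tilde\Psi_m$.
\end{proof}

\section{Control of the radiation}\label{s-rad}

Fix the intervals
\[
I=\big[\tfrac13A(0),\tfrac23A(0)\big],\qquad I'=\big[\tfrac14A(0),\tfrac34A(0)\big].
\]
For $z\in I'$, the set $\{U_0=z\}$ is a regular closed curve in $|\theta|<\pi/2$. On this curve the function $y$ has exactly two critical points. They lie on the line $\theta=0$, and they are non-degenerate because $\p_\theta^2U_0\ne0$ there.

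These properties are stable under perturbation. So for any background, small $|\tau|$, and $z\in I$, the function $y-\tau\theta$ has exactly two critical points on the closed curve $\{U=z\}$, both non-degenerate. They solve
\begin{equation}\label{crit}
U=z,\qquad\p_\theta U+\tau\p_yU=0.
\end{equation}
By symmetry the critical values are $\pm H(z,\tau)$, with $H>0$. For $U=U_0$ and $\tau=0$, the function $H$ is the inverse of $A$. Hence
\begin{equation}\label{twist}
|\p_zH|\ge C^{-1}.
\end{equation}
We put
\[
\tau_m=m/\ell_m=O(\e),\qquad\Phi_m(z)=\ell_mH(z,\tau_m)-\pi/4.
\]

\begin{lemma}\label{l-phase}
If $M$ is large enough, then for every real smooth $\gamma$ supported in $I$,
\[
R_mG[\gamma(U)]=\ell_m^{-1/2}\Re\int\gamma\,b_me^{i\Phi_m}dz,\qquad
\norm{b_m-b(\cdot,\tau_m)}_{C^2(I)}\le C\ell_m^{-1/3}.
\]
Here $b_m$ does not depend on $\gamma$. The amplitude $b(z,\tau)\ge C^{-1}$ is a smooth function of $\tau$ and of the values of $\nabla U$ and $\nabla^2U$ at a solution of (\ref{crit}).
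\end{lemma}

\begin{proof}
By Lemma~\ref{l-Psi} and the coarea formula, the left-hand side equals
\[
\Re\int\gamma(z)\Big(\oint_{U=z}e^{i\ell_m(y-\tau_m\theta)}\,\sigma_m\,\frac{dl}{|\nabla U|}\Big)dz.
\]
We apply the stationary phase method with the parameters $z,\tau$ to the inner integral; see \cite[Section 7.7]{Hor}. Away from the critical points, integration by parts gives a contribution that is $O(\ell_m^{-2})$ in $C^2(I)$, even after multiplication by $e^{-i\Phi_m}$. Near the critical points, the Morse lemma with parameters turns $y-\tau\theta$ into $\pm(H-t^2)$. The two contributions are then $\ell_m^{-1/2}e^{\pm i\Phi_m}b_m^\pm(z)$, and derivatives of $b_m^\pm$ in $z$ fall only on the amplitude. Therefore, in $C^2(I)$,
\[
b_m^\pm=\tfrac12b(\cdot,\tau_m)+O\big(\ell_m^{-1}+\norm{\sigma_m-1}_{C^k}\big)
\]
for an absolute constant $k$. Here $b=2\sqrt{2\pi}\,|\nabla U|^{-1}|\p_l^2(y-\tau\theta)|^{-1/2}$, which takes the same value at both critical points. Only a fixed number of derivatives of $U$ has been used. It remains to put $b_m=b_m^++\overline{b_m^-}$ and to use Lemma~\ref{l-Psi}.
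\end{proof}

Fix a real $\chi\in C_c^\infty(I)$ with $\int\chi=1$. The control for the $n$-th wave, and its effect on the $m$-th wave, are
\begin{equation}\label{controls}
\psi_n(z)=\frac{2\ell_n^{1/2}\chi(z)}{b(z,\tau_n)}\cos\Phi_n(z),\qquad
T_{mn}=R_mG[\psi_n(U)],\qquad m,n\in\mathcal M.
\end{equation}

\begin{lemma}\label{l-T}
For every background,
\begin{equation}\label{T-low}
|T_{mm}-1|\le C\e^{1/3},\qquad|T_{mn}|\le C\e^2|m-n|^{-3/2}\quad(m\ne n).
\end{equation}
If the background has frequency $\lambda$, then for all $s$
\begin{gather}
\norm{\psi_n}_s+\norm{G[\psi_n(U)]}_s\le C_s\ell_n^{1/2}(\ell_n+\lambda)^s,\label{psi-high}\\
|T_{mn}|\le C_s\ell_n^{1/2}\Big(\frac{\ell_n+\lambda}{\ell_m}\Big)^s.\label{T-high}
\end{gather}
\end{lemma}

\begin{proof}
By Lemma~\ref{l-phase},
\[
T_{mn}=\Big(\frac{\ell_n}{\ell_m}\Big)^{1/2}\Re\int\frac{\chi\,b_m}{b(\cdot,\tau_n)}
\big(e^{i(\Phi_m-\Phi_n)}+e^{i(\Phi_m+\Phi_n)}\big)dz.
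\]
The differential of $(\ell,\nu)\mapsto\ell H(z,\nu/\ell)$ is $(H-\tau\p_\tau H)\,d\ell+\p_\tau H\,d\nu$, where $\tau=\nu/\ell$. We integrate it along the segment from $(\ell_n,n)$ to $(\ell_m,m)$. By (\ref{ell}), this gives the case of the minus sign in
\[
\p_z(\Phi_m\mp\Phi_n)=(\ell_m\mp\ell_n)\big(\p_zH(z,0)+O(\e)\big),
\]
with the error measured in $C^2(I)$. The case of the plus sign is immediate.

By (\ref{twist}) we can integrate by parts twice in each term, except in the first one when $m=n$. That term equals $1+O(\ell_m^{-1/3})$. For $m\ne n$ we obtain
\[
|T_{mn}|\le C(\ell_n/\ell_m)^{1/2}|\ell_m-\ell_n|^{-2}.
\]
Since $\ell_n/\ell_m\le C|m-n|$, this proves (\ref{T-low}).

Now assume (\ref{freq}). The functions $U$, $\nabla U$, and $\nabla^2U$ obey bounds of the type $\norm W_{C^s}\le C_s\lambda^{(s-1)_+}$. Such bounds are preserved by composition and by the inversion of uniformly non-degenerate maps. Indeed, for $s\ge1$ they say that the derivatives of $\lambda W(\cdot/\lambda)$ are bounded. By (\ref{crit}) they hold for $H(\cdot,\tau_n)$ and $b(\cdot,\tau_n)$. The chain rule then gives
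\[
\norm{\psi_n}_{C^s}+\norm{\psi_n(U)}_{C^s}\le C_s\ell_n^{1/2}(\ell_n+\lambda)^s.
\]
Both functions are supported in fixed compact sets. So (\ref{psi-high}) follows from Lemma~\ref{l-G}~(ii), and then (\ref{T-high}) follows from (\ref{R}).
\end{proof}

We can now solve the linearized equation in decaying functions for an arbitrary admissible source.

\begin{proposition}\label{p-lin}
Let the background have frequency $\lambda\ge\e^{-8}$. Let $h$ be admissible, with $\norm h_s\le\Gamma_s\lambda^s$ for all $s$. Then there are an admissible $v\in X^\infty$ and a real smooth $\gamma$ supported in $I$ such that
\begin{gather}
\cP v-q\cQ v-\gamma(U)=h,\label{lin}\\
\norm v_s+\norm\gamma_s\le C_s\lambda^{\frac54s+3}\norm h_0^{9/10}\qquad\text{for all }s.\label{lin-est}
\end{gather}
\end{proposition}

\begin{proof}
Write $T=1+\mathcal E$. By (\ref{T-low}), $\sum_n|\mathcal E_{mn}|\le\frac1{16}$ if $\e_0$ is small. So the system
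\begin{equation}\label{system}
\sum_nT_{mn}\beta_n=\rho_m:=-R_mGh,\qquad m\in\mathcal M,
\end{equation}
has a unique bounded solution, and $|\beta_n|\le C\norm h_0$.

Let $\Lambda=\lambda^{9/8}$ and $\varrho_m=\max(1,m/\Lambda)$. We claim that
\begin{equation}\label{decay}
|\beta_m|\le C_s\varrho_m^{-s}\qquad\text{for all }s\ge2.
\end{equation}
Fix $s$. For $Z\ge1$ put $w_m=\min(Z,\varrho_m^s)$. By (\ref{R}) and Lemma~\ref{l-G}~(ii), $w_m|\rho_m|\le C_s$. For $m\ge\Lambda$ we split $\sum_n|\mathcal E_{mn}|w_m/w_n$ into three parts.

For $n\ge(1-1/s)m$ we have $w_m/w_n\le4$. These terms contribute at most $\frac14$.

For $m^{1-1/(4s)}\le n<(1-1/s)m$ we have $w_m/w_n\le m^{1/4}$ and $|m-n|>m/s$. By (\ref{T-low}), these terms contribute at most $C_sm^{-1/4}$.

For the remaining $n$ we have $n<m^{1-1/(4s)}$. Since $\e^{-1}\le\lambda\le m^{8/9}$,
\[
\ell_n^{1/2}\le Cm,\qquad(\ell_n+\lambda)/\ell_m\le Cm^{-1/(9s)},\qquad w_m/w_n\le m^s.
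\]
We use (\ref{T-high}) with $9s(s+3)$ in place of $s$. These terms contribute at most $C_sm^{-1}$.

So there is $m_s$, independent of $\e$, $\lambda$, and $Z$, such that the whole sum is at most $\frac12$ when $m\ge\max(\Lambda,m_s)$. For such $m$, equation (\ref{system}) gives
\[
w_m|\beta_m|\le C_s+\tfrac12\sup_nw_n|\beta_n|.
\]
For the other $m$ we have $w_m\le m_s^s$, so $w_m|\beta_m|\le C_s$. The supremum is finite, hence at most $2C_s$. Letting $Z\to\infty$ proves (\ref{decay}).

A weighted geometric mean of the two bounds on $\beta_n$ gives
\[
|\beta_n|\le C_s\norm h_0^{9/10}\varrho_n^{-s-2}.
\]
Set
\[
\gamma=\sum_n\beta_n\psi_n,\qquad F=Gh+G[\gamma(U)].
\]
Since $\e^{-1}\le\lambda^{1/8}$, we have $\ell_n+\lambda\le C\lambda^{5/4}\varrho_n$. Also $\sum_n\varrho_n^{-3/2}\le C\Lambda$. So (\ref{psi-high}) yields
\[
\norm\gamma_s+\norm{G[\gamma(U)]}_s\le C_s\lambda^{\frac54s+\frac74}\norm h_0^{9/10}.
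\]
Interpolation between $X^0$ and $X^{10s}$ gives $\norm{Gh}_s\le C_s\lambda^s\norm h_0^{9/10}$.

By (\ref{system}), $R_mF=0$ for all $m$. Lemma~\ref{l-K}~(ii) provides $v$ with $\cP v=F$ and $\cQ v=KF$, and this $v$ satisfies (\ref{lin-est}). Finally, $\cP v-q\cQ v=(1-qK)F=h+\gamma(U)$.
\end{proof}

\section{Nonlinear estimates}\label{s-nl}

Let $N\in C^\infty(\R)$ with $N(0)=N'(0)=0$, and let $V\in X^\infty$ be admissible. We call the pair $(N,V)$ \emph{good} if $U=\cQ V$ and $q=N'(U)$ satisfy
\[
\norm{U-U_0}_M+\norm{q-q_0}_M<\delta_0/2.
\]

\begin{proposition}\label{p-newton}
Let $\mathcal B$ be a set of good pairs that is bounded in $C^\infty(\R)\times X^\infty$. Let $k\ge M+3$ and $r=2k+100$. There is $\lambda_\ast$, depending only on $k$ and on the bounds for $\mathcal B$, with the following property. If $(N,V)\in\mathcal B$ and
\[
\norm{\cP V-N(\cQ V)}_0\le\lambda_0^{-r}\qquad\text{for some }\lambda_0\ge\max(\lambda_\ast,\e^{-8}),
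\]
then there are an admissible $\tilde V\in X^\infty$ and a real smooth $\gamma$ supported in $I'$ such that
\[
\cP\tilde V=(N+\gamma)(\cQ\tilde V),\qquad\norm{\tilde V-V}_k+\norm\gamma_k\le\lambda_0^{-1}.
\]
\end{proposition}

\begin{proof}
For $W=(v,\gamma)$ put $\norm W_s=\norm v_s+\norm\gamma_s$ and
\[
\mathcal G(W)=\cP(V+v)-(N+\gamma)\big(\cQ(V+v)\big).
\]
Let $\Pi_\lambda$ be the Fourier cutoff to frequencies of size at most $\lambda$. Let $\chi_1\in C_c^\infty(I')$ equal $1$ on $I$. Define
\[
S_\lambda(v,\gamma)=\Big(\frac{\Pi_\lambda(\cosh(y/2)v)}{\cosh(y/2)},\ \chi_1\Pi_\lambda\gamma\Big).
\]
This operator preserves admissibility. If the second component of $w$ is supported in $I$, then
\begin{equation}\label{smoothing}
\norm{S_\lambda w}_s\le C_s\lambda^s\norm w_0,\qquad
\norm{w-S_\lambda w}_3\le C_s\lambda^{3-s}\norm w_s\quad(s\ge3).
\end{equation}

Starting from $W_0=0$, we set
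\[
\lambda_{j+1}=\lambda_j^{3/2},\qquad\mathcal G'(W_j)w_j=-\mathcal G(W_j),\qquad W_{j+1}=W_j+S_{\lambda_{j+1}}w_j.
\]
If $W_j=(v_j,\gamma_j)$, the equation for $w_j$ is (\ref{lin}) with
\[
U=\cQ(V+v_j),\qquad q=(N+\gamma_j)'(U),\qquad h=-\mathcal G(W_j).
\]
Let $d_j=\norm{\mathcal G(W_j)}_0$. We prove by induction that the scheme is well defined and that
\begin{equation}\label{induction}
d_j\le\lambda_j^{-r},\qquad\norm{w_i}_0\le\lambda_{i+1}^{-k-1}\quad(i<j).
\end{equation}
This holds for $j=0$. Assume it for some $j$. By (\ref{smoothing}),
\begin{equation}\label{W}
\norm{W_j}_s\le C_s\sum_{i=1}^j\lambda_i^{s-k-1}\le C_s\lambda_1^{-1}\lambda_j^{(s-k)_+}.
\end{equation}
We use the standard composition estimate
\[
\norm{\phi(U)}_s\le C_s\big(\norm\phi_{C^1}\norm U_s+\norm\phi_{C^s}\norm U_1\big),\qquad s\ge1.
\]
It holds when $\phi(0)=0$ and $U$ is bounded in $C^1$, and the norms of $\phi$ are taken on an interval containing the range of $U$. Together with (\ref{PQ}) and (\ref{W}), it shows for large $\lambda_\ast$ that $(U,q)$ is a background of frequency $\lambda_j$, and that $\norm h_s\le\Gamma_s\lambda_j^s$. The constants $\Gamma_s$ come only from $\mathcal B$, from (\ref{smoothing}), and from these standard estimates. In particular they do not depend on $j$, $\e$, or $\lambda_0$.

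Proposition~\ref{p-lin} now gives $w_j$ with
\begin{equation}\label{w}
\norm{w_j}_s\le C_s\lambda_j^{\frac54s+3}d_j^{9/10}.
\end{equation}
In particular $\norm{w_j}_0\le C\lambda_j^{3-9r/10}\le\lambda_{j+1}^{-k-1}$. By Taylor's formula, (\ref{smoothing}), and (\ref{w}), for every $s\ge3$,
\begin{equation}\label{d}
\begin{aligned}
d_{j+1}&\le C\norm{S_{\lambda_{j+1}}w_j}_3^2+C\e^{-2}\norm{w_j-S_{\lambda_{j+1}}w_j}_3\\
&\le C\lambda_j^{14}d_j^{9/5}+C_s\lambda_j^{9-s/4}.
\end{aligned}
\end{equation}
With $s=6r+40$ and $\lambda_\ast$ large, this is at most $\lambda_j^{-3r/2}=\lambda_{j+1}^{-r}$. The induction is complete.

If $d_j=O(\lambda_j^{-\alpha})$ as $j\to\infty$, with $\alpha\ge100$, then (\ref{d}) gives $d_j=O(\lambda_j^{-11\alpha/10})$. So $d_j$ decays faster than every power of $\lambda_j$. By (\ref{smoothing}) and (\ref{w}), the sequence $W_j$ converges in every norm $\norm\cdot_s$. Its limit solves $\mathcal G(W)=0$, and $\norm W_k\le C\lambda_1^{-1}\le\lambda_0^{-1}$ by (\ref{W}).
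\end{proof}

\section{Choosing the nonlinearity}\label{s-choice}

We take $\delta_0$ so small that (\ref{close}) implies $\p_\theta U\not\equiv0$ and $|U|<2A(0)$. Then every solution of (\ref{eq}) with $\norm{\cQ V-U_0}_M\le\delta_0$ gives a breather. We say that $V$ is a \emph{good breather of $f$ at the scale $\e$} if it solves (\ref{eq}) and the pair $(N,V)$ is good. Adding $\gamma$ to $N$ amounts to adding to $f$ the function
\begin{equation}\label{g}
g(u)=a\eta^p\gamma(u/\eta),\qquad\operatorname{supp}g\subset\eta I'.
\end{equation}

\begin{lemma}\label{l-persist}
Let $V$ be a good breather of $f$ at a scale $\e\le\e_0$. Let $f_i\to f$ in $C^\infty$, with $f_i(0)=f_i'(0)=0$. Then for large $i$ there is $g_i$ supported in $\eta I'$ such that $f_i+g_i$ has a good breather $V_i$ at the scale $\e$. Moreover, $g_i\to0$ in $C^\infty$ and $V_i\to V$ in $X^\infty$.
\end{lemma}

\begin{proof}
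For large $i$ the pairs $(N_i,V)$ are good and form a bounded set, and their residuals tend to zero. For each fixed large $k$, Proposition~\ref{p-newton} applies with $\lambda_0=\max(\lambda_\ast,\e^{-8},k)$ once $i$ is large. Let $k=k(i)$ tend to infinity slowly.
\end{proof}

\subsubsection*{Conclusion of the proof of Theorems~\ref{main} and~\ref{main-kg}}

(i) Let $N_\e(z)=f_0(\eta z)/(a\eta^p)$, and let $V^\e$ be the approximate solution of Lemma~\ref{l-approx}. The pairs $(N_\e,V^\e)$ converge to $(z^p,U_0)$. For small $\e$ they are good and form a bounded set. Their residuals are $O(\e^n)$ for every $n$. So, for each fixed $k\ge M+3$, Proposition~\ref{p-newton} applies with $\lambda_0=\e^{-k}$ once $\e$ is small.

Let $k=k(\e)$ tend to infinity slowly. We obtain exact solutions whose corrections $\tilde V-V^\e$ and $\gamma$ are $O(\e^n)$ in every norm, for every $n$. Since $\eta$ is a constant times a power of $\e$, the function $g_\e$ given by (\ref{g}) obeys the same bounds. These breathers are good for small $\e$.

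(ii) We construct $f_1,f_2,\dots$ and scales $\e_1>\e_2>\dots$, with amplitudes $\eta_1<\delta/A(0)$ and $\eta_{j+1}<\eta_j/8$, such that
\begin{itemize}
\item $f_J-f_0$ is supported in $\eta_1I'\cup\dots\cup\eta_JI'$;
\item $f_J$ has a good breather $V_{j,J}$ at the scale $\e_j$, for each $j\le J$.
\end{itemize}
The breather at the scale $\e_{j+1}$ satisfies $|u|<2\eta_{j+1}A(0)<\frac14\eta_jA(0)$. So a change of the nonlinearity on $\eta_jI'$ does not affect the breathers at smaller scales.

Suppose $f_J$ is given, $J\ge0$, and let $\e\to0$ along a sequence. Since $f_J=f_0$ near the origin, part (i) shows that $f_J+g_\e$ has a good breather at the scale $\e$. Also $f_J+g_\e\to f_J$ in $C^\infty$. We apply Lemma~\ref{l-persist} at the scales $\e_J,\e_{J-1},\dots,\e_1$, in this order. Each application restores one breather and leaves the smaller ones intact. All the corrections tend to zero in every norm. Taking $\e_{J+1}$ far enough along the sequence, we get $f_{J+1}$ with
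\[
\norm{f_{J+1}-f_J}_{C^{k+J}}+\sum_{j\le J}\norm{V_{j,J+1}-V_{j,J}}_J<2^{-J-2}\delta.
\]
As $J\to\infty$, the functions $f_J$ converge in $C^\infty$ to some $f$, and each $V_{j,J}$ converges in $X^\infty$. The limits solve (\ref{eq}) for $f$ and satisfy (\ref{close}). They give the breathers $B_j$. \qed

\section{Perturbations of a stable solitary wave}\label{s-sol}

We prove Theorem~\ref{soliton} by the backward construction used for multi-solitons in \cite{Mar}. Write $B=B_j$, $\e=\e_j$, and $\norm\cdot=\norm\cdot_{H^1}$. In this section $\br{\cdot,\cdot}$ is the scalar product of $L^2(\R)$. Since $p=3$, the bound (\ref{close}) gives
\[
|\p_x^iB|\le C\e\,e^{-\e|x-c_\e t|/2},\qquad i\le3.
\]
As $c-c_\e>2$, all terms that couple $B$ to the solitary wave are $O(e^{-\e t})$. The constants below do not depend on $\e$ unless indicated.

Let $u_n$ solve (\ref{gkdv}) with $u_n(n)=\phi_c(\cdot-cn)+B(n)$. It is smooth as long as it is bounded in $H^1$ \cite{Kat}. For $t\le n$ write
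\[
u_n=\Phi+B+w,\qquad\Phi=\phi_c(x-ct-\xi(t)),\qquad\br{w,\Phi_x}=0,
\]
so that
\[
w_t+\p_x\big(w_{xx}+f(u_n)-f(\Phi)-f(B)\big)=\dot\xi\,\Phi_x.
\]
Assume that $\norm w\le e^{-\e t/4}$ and $|\xi|\le1$ on an interval $[t_0,n]$, where $t_0\ge T$ and $T=T(\e)$ is large. Differentiating the orthogonality condition gives $|\dot\xi|\le C(\norm w+e^{-\e t})$. Hence $|\xi|\le C_\e e^{-\e t/4}$.

Let $\mathscr L=E+c\mathscr N$, $\mathcal H=-\p_x^2+c-f'(\Phi)$, and $Y=\mathscr L'(B)=-B_{xx}+cB-f(B)$. Then
\[
\mathcal H\Phi_x=0,\qquad Y_t+Y_{xxx}+f'(B)Y_x=0,\qquad|f''(B)Y_x|\le C\e^2.
\]
So the terms linear in $w$ cancel in the following two derivatives:
\[
\Big|\frac d{dt}\br{w,\Phi}\Big|\le C\big(\norm w^2+e^{-\e t}\big),\qquad
\Big|\frac d{dt}\br{w,Y}\Big|\le C\big(\e^2\norm w^2+\norm w^3+e^{-\e t}\big).
\]
Integrating from $t$ to $n$, we get
\[
|\br{w,\Phi}|\le C_\e e^{-\e t/2},\qquad|\br{w,Y}|\le C\e\,e^{-\e t/2}+C_\e e^{-3\e t/4}.
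\]
The conservation of $\mathscr L(u_n)$ and of $\mathscr L(B)$ gives
\[
\tfrac12\br{\mathcal Hw,w}=-\br{w,Y}+O\big(\e^2\norm w^2+\norm w^3+e^{-\e t}\big).
\]
Since $\mathscr N_c'>0$, every $w$ orthogonal to $\Phi_x$ satisfies $\norm w^2\le C\br{\mathcal Hw,w}+C\br{w,\Phi}^2$; see \cite{BSS}. Therefore
\[
\norm w^2\le C\e\,e^{-\e t/2}+C_\e e^{-3\e t/4}\le\tfrac14e^{-\e t/2},
\]
if $\e$ is small and then $T$ is large.

By continuity, the bounds on $w$ and $\xi$ hold on $[T,n]$. Hence
\[
\norm{u_n(t)-\phi_c(\cdot-ct)-B(t)}\le C_\e e^{-\e t/4},\qquad T\le t\le n.
\]
The derivatives $\p_tu_n$ are bounded in $H^{-2}$. So a subsequence converges locally uniformly, and weakly in $H^1$ for each $t\ge T$. The limit solves (\ref{gkdv}) and obeys the same bound. This proves Theorem~\ref{soliton}. \qed

\appendix
\section{Appendix: Existence of approximate breathers}\label{s-app}

The following expansion is classical; compare \cite{SK,GS}. Recall that $N_\e(z)=f_0(\eta z)/(a\eta^p)$.

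\begin{lemma}\label{l-approx}
There is a bounded family of admissible functions $V^\e\in X^\infty$ such that $V^\e\to U_0$ in $X^\infty$ as $\e\to0$, and
\[
\norm{\cP V^\e-N_\e(\cQ V^\e)}_s=O(\e^n)\qquad\text{for all }s,n.
\]
\end{lemma}

\begin{proof}
The parameter $\e$ is a constant times the integer power $\eta^{(p-1)/2}$. The function $N_\e(z)$ is smooth in $(\eta,z)$ and equals $z^p$ at $\eta=0$. Split (\ref{eq}) into
\[
\e^2\cP(1-\Pi)V=\e^2(1-\Pi)N_\e(\cQ V),\qquad\cP\Pi V=\Pi N_\e(\cQ V).
\]
The operators $\e^2\cP$, $\cP\Pi$, and $\cQ$ are polynomials in $\e$. At $\e=0$ we have $\cQ=1$ and $\cP\Pi=(1-\p_y^2)\Pi$, while $\e^2\cP_n$ is a nonzero constant for $n\ne\pm1$.

We look for a formal solution $\sum_j\eta^jV^{(j)}$, where the $V^{(j)}\in X^\infty$ are admissible trigonometric polynomials in $\theta$. By (\ref{envelope}), $V^{(0)}=U_0$ solves both equations at order zero.

At order $j\ge1$, the first equation determines $(1-\Pi)V^{(j)}$ from the earlier terms. The second equation then takes the form
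\[
(1-\p_y^2-\Pi q_0)\Pi V^{(j)}=h,
\]
where $h=\Pi h\in X^\infty$ is admissible and known. By Lemma~\ref{l-G}, it has the solution $\Pi V^{(j)}=K^0(1-q_0K^0)^{-1}h\in X^\infty$.

Borel's lemma gives a smooth curve of admissible functions in $X^\infty$ with this Taylor series in $\eta$. It has the required properties.
\end{proof}

\begin{thebibliography}{GGSZ25}
\bibitem[AKT08]{AKT} H. Arod\'z, P. Klimas, and T. Tyranowski, \emph{Compact oscillons in the signum-Gordon model}, Phys. Rev. D 77 (2008), 047701.
\bibitem[AM13]{AM} M. A. Alejo and C. Mu\~noz, \emph{Nonlinear stability of mKdV breathers}, Comm. Math. Phys. 324 (2013), 233--262.
\bibitem[BCLS11]{BCLS} C. Blank, M. Chirilus-Bruckner, V. Lescarret, and G. Schneider, \emph{Breather solutions in periodic media}, Comm. Math. Phys. 302 (2011), 815--841.
\bibitem[BMW94]{BMW} B. Birnir, H. P. McKean, and A. Weinstein, \emph{The rigidity of sine-Gordon breathers}, Comm. Pure Appl. Math. 47 (1994), 1043--1051.
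\bibitem[Bre83]{Bre} H. Brezis, \emph{Periodic solutions of nonlinear vibrating strings and duality principles}, Bull. Amer. Math. Soc. 8 (1983), 409--426.
\bibitem[BSS87]{BSS} J. L. Bona, P. E. Souganidis, and W. A. Strauss, \emph{Stability and instability of solitary waves of Korteweg--de Vries type}, Proc. Roy. Soc. London A 411 (1987), 395--412.
\bibitem[CCP07]{CCP} A. Comech, S. Cuccagna, and D. E. Pelinovsky, \emph{Nonlinear instability of a critical traveling wave in the generalized Korteweg--de Vries equation}, SIAM J. Math. Anal. 39 (2007), 1--33.
\bibitem[Den93]{Den93} J. Denzler, \emph{Nonpersistence of breather families for the perturbed sine Gordon equation}, Comm. Math. Phys. 158 (1993), 397--430.
\bibitem[Den95]{Den95} J. Denzler, \emph{Second order nonpersistence of the sine Gordon breather under an exceptional perturbation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 12 (1995), 201--239.
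\bibitem[GGSZ25]{GGSZ} O. M. L. Gomide, M. Guardia, T. M. Seara, and C. Zeng, \emph{On small breathers of nonlinear Klein--Gordon equations via exponentially small homoclinic splitting}, Invent. Math. 240 (2025).
\bibitem[GS01]{GS} M. D. Groves and G. Schneider, \emph{Modulating pulse solutions for a class of nonlinear wave equations}, Comm. Math. Phys. 219 (2001), 489--522.
\bibitem[H\"or83]{Hor} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.
\bibitem[Kat83]{Kat} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation}, Adv. Math. Suppl. Stud. 8, Academic Press, 1983, 93--128.
\bibitem[Kic91]{Kic} S. Kichenassamy, \emph{Breather solutions of the nonlinear wave equation}, Comm. Pure Appl. Math. 44 (1991), 789--818.
\bibitem[Lu14]{Lu} N. Lu, \emph{Small generalized breathers with exponentially small tails for Klein--Gordon equations}, J. Differential Equations 256 (2014), 745--770.
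\bibitem[Mar05]{Mar} Y. Martel, \emph{Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg--de Vries equations}, Amer. J. Math. 127 (2005), 1103--1140.
\bibitem[MM08]{MM} Y. Martel and F. Merle, \emph{Asymptotic stability of solitons of the gKdV equations with general nonlinearity}, Math. Ann. 341 (2008), 391--427.
\bibitem[Mos61]{Mos} J. Moser, \emph{A new technique for the construction of solutions of nonlinear differential equations}, Proc. Nat. Acad. Sci. USA 47 (1961), 1824--1831.
\bibitem[MP19]{MP} C. Mu\~noz and G. Ponce, \emph{Breathers and the dynamics of solutions in KdV type equations}, Comm. Math. Phys. 367 (2019), 581--598.
\bibitem[Mu\~n10]{Mun} C. Mu\~noz, \emph{On the inelastic two-soliton collision for gKdV equations with general nonlinearity}, Int. Math. Res. Not. (2010); arXiv:0903.1240.
\bibitem[PG97]{PG} D. E. Pelinovsky and R. H. J. Grimshaw, \emph{Structural transformation of eigenvalues for a perturbed algebraic soliton potential}, Phys. Lett. A 229 (1997), 165--172.
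\bibitem[PW94]{PW} R. L. Pego and M. I. Weinstein, \emph{Asymptotic stability of solitary waves}, Comm. Math. Phys. 164 (1994), 305--349.
\bibitem[Wad73]{Wad} M. Wadati, \emph{The modified Korteweg--de Vries equation}, J. Phys. Soc. Japan 34 (1973), 1289--1296.
\bibitem[Wei85]{Wei} A. Weinstein, \emph{Periodic nonlinear waves on a half-line}, Comm. Math. Phys. 99 (1985), 385--388.
\end{thebibliography}
\end{document}
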